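\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sg}{\mathrm{sc}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\im}{Im}

\title[Prescribed spectral types]{Random Spectral Weights, Localization, and Prescribed Spectral Types}
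\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three spectral types of an ergodic Jacobi matrix can be prescribed independently. Any two essentially closed compact sets and any potentially perfect compact set, not all empty, are the almost sure absolutely continuous, singular continuous, and pure point spectra of a single ergodic family. This characterizes the possible pairs of absolutely continuous and pure point spectra. It also gives ergodic families whose three spectra are one and the same interval, so that no mobility edge separates the localized states from the extended ones. The construction uses finite Jacobi matrices whose spectral weights are independent and log-uniform on a range determined by the Lyapunov exponent. Their local limits have a prescribed density of states and are Anderson localized wherever the Lyapunov exponent is positive.
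\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The absolutely continuous, singular continuous, and pure point spectra of an ergodic operator are almost surely three fixed closed sets \cite{PF}. In one dimension, Kotani theory identifies the first with the essential closure of the set where the Lyapunov exponent vanishes \cite{Ko84,Si83}. Much less is known about the relative position of the three sets. Mixed spectrum has been found in several quasiperiodic models; see, for example, \cite{FK,Bo,Av,Zh,BK}. In these works the different types are exhibited on disjoint energy intervals.

Such a separation is what one expects from an argument of Mott \cite{Mo}. A localized state at the energy of extended states should hybridize with them, so the two kinds of states should be divided by mobility edges. The argument is heuristic. It can be evaded by direct sums, by other models with several channels, and by giving up stationarity \cite{XZC,KK,DGK}. None of these devices is available for a scalar ergodic Jacobi matrix. It is therefore natural to ask whether separation is forced in this setting and, more generally, which sets can occur as the almost sure spectra of the different types.

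We show that separation is not forced. The absolutely continuous and pure point spectra each satisfy one classical condition, and there is no relation between them. The proof has two parts. Potential theory provides a Lyapunov exponent that vanishes on one dense family of Cantor sets and is positive on another. We then construct an ergodic operator that has this Lyapunov exponent and is localized wherever it is positive.

The second part cannot rely on the usual rank-one averaging \cite{SW}, because an ergodic operator with absolutely continuous spectrum is deterministic and its coefficients cannot be varied one at a time. We place the randomness in the spectral data instead. The weight of a single eigenvalue can be varied freely, and varying it moves the corresponding eigenvector along the lattice.

We consider Jacobi matrices
\begin{equation*}
 [Ju]_n=a_nu_{n+1}+a_{n-1}u_{n-1}+b_nu_n,\qquad n\in\Z,
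\end{equation*}
with $a_n\geqslant0$ and $b_n\in\R$. Those with $\|J\|\leqslant R$ form a compact space $\mathcal J_R$ in the product topology, on which the shift $T$ acts. A \emph{stationary family} is a $T$-invariant Borel probability measure $\PP$ on some $\mathcal J_R$ with $\EE\log a_0>-\infty$. It is an \emph{ergodic family} if $\PP$ is ergodic. Let $\mu_n=\mu_n^J$ be the spectral measure of $\delta_n$. The density of states $N$, the mean hopping $\alpha$, and the Lyapunov exponent $L$ are given by
\begin{equation}\label{eq:thouless}
 N=\EE\mu_0,\qquad \log\alpha=\EE\log a_0,\qquad L(z)=\int\log|z-t|\dd N(t)-\log\alpha .
\end{equation}
The last identity is the Thouless formula, which we take as the definition of $L$. As usual, $\sigma_{\pp}(J)$ is the closure of the set of eigenvalues.

\subsection{Admissible pairs and random spectral weights}

Let $N$ be a compactly supported probability measure on $\R$ and let $\alpha>0$. We call $(N,\alpha)$ an \emph{admissible pair} if the function $L$ in \eqref{eq:thouless} is nonnegative on $\C$. The data of every ergodic family form an admissible pair.

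A compact set $X\subset\R$ is \emph{essentially closed} if $X\cap I$ has positive Lebesgue measure for every open interval $I$ that meets $X$. It is \emph{potentially perfect} \cite{Si07} if each such $X\cap I$ has positive logarithmic capacity. The empty set has both properties.

Given an admissible pair, we choose points $E_1,\dots,E_p$ that are distributed according to $N$. We then form the $p\times p$ Jacobi matrix whose spectral measure is proportional to
\begin{equation}\label{eq:intro-weights}
 \sum_{j=1}^pe^{-\phi_j}\delta_{E_j},\qquad \phi_j\text{ independent and uniform on }[0,2pL(E_j)].
\end{equation}
The length of the window matters in two opposite ways. It is long enough to force the $j$-th eigenvector to decay at a rate at least $L(E_j)$ on average. It is short enough to keep the geometric mean of the off-diagonal entries from falling below $\alpha$. By the concavity of the logarithmic energy, both bounds must be sharp in the limit $p\to\infty$. This determines the density of states of almost every ergodic component.

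\subsection{Main results}

Our main theorem prescribes the three spectra at once. The three sets may overlap in any way.

\begin{theorem}[Prescribed spectral types]\label{thm:types}
Let $\Sigma_{\ac},\Sigma_{\sg},\Sigma_{\pp}\subset\R$ be compact and not all empty. Assume that $\Sigma_{\ac}$ and $\Sigma_{\sg}$ are essentially closed and that $\Sigma_{\pp}$ is potentially perfect. Then there is an ergodic family for which the following hold almost surely.
\begin{enumerate}
\item $\sigma_{\ac}(J)=\Sigma_{\ac}$, $\sigma_{\sg}(J)=\Sigma_{\sg}$, and $\sigma_{\pp}(J)=\Sigma_{\pp}$.
\item Every eigenvalue $E$ has $L(E)>0$, and its eigenvector satisfies
\begin{equation}\label{eq:rate}
 \lim_{|n|\to\infty}\frac1{2|n|}\log\big(u_n^2+u_{n+1}^2\big)=-L(E).
\end{equation}
\item If $\Sigma_{\ac}\neq\emptyset$, then $\inf_na_n>0$.
\end{enumerate}
\end{theorem}

The point spectrum is supplied by the following result. It requires no regularity of $N$ or $L$, and it allows $L$ to vanish on a dense subset of the spectrum.

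\begin{theorem}[Localization with prescribed Lyapunov exponent]\label{thm:loc}
For every admissible pair $(N,\alpha)$ there is an ergodic family with density of states $N$ and mean hopping $\alpha$ that has the following property. Almost surely, the spectral measures of $J$ are pure point on $\{E\in\R:L(E)>0\}$, and \eqref{eq:rate} holds for every eigenvalue in this set.
\end{theorem}

\begin{corollary}[Characterization of the possible pairs]\label{cor:pairs}
Two compact sets $\Sigma_{\ac},\Sigma_{\pp}\subset\R$ are the almost sure absolutely continuous and pure point spectra of an ergodic family if and only if $\Sigma_{\ac}$ is essentially closed and $\Sigma_{\pp}$ is potentially perfect. Unless both sets are empty, the family can be chosen without singular continuous spectrum.
\end{corollary}

\begin{corollary}[Coexistence on an interval]\label{cor:mott}
There is an ergodic family with $\inf_na_n>0$ and exponentially decaying eigenvectors such that, almost surely,
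\begin{equation*}
 \sigma(J)=\sigma_{\ac}(J)=\sigma_{\pp}(J)=[-2,2],\qquad \sigma_{\sg}(J)=\emptyset .
\end{equation*}
There is another such family with
\begin{equation*}
 \sigma(J)=\sigma_{\ac}(J)=\sigma_{\sg}(J)=\sigma_{\pp}(J)=[-2,2].
\end{equation*}
\end{corollary}

\subsection{Significance of the results}

We know of no earlier ergodic Jacobi matrix for which two of the three spectra share an interval. In Corollary~\ref{cor:mott}, every subinterval of the spectrum carries both Anderson localized states and absolutely continuous states. Thus the conclusion of Mott's argument does not follow from ergodicity and one-dimensionality alone.

The inverse results known to us produce one spectral type at a time. Sodin and Yuditskii \cite{SY} obtain purely absolutely continuous spectrum on every homogeneous set. Craig \cite{Cr} and P\"oschel \cite{Po} obtain pure point spectrum from suitably separated sequences of eigenvalues. Corollary~\ref{cor:pairs} treats both types together under necessary and sufficient conditions. For the singular continuous part our hypothesis is sufficient but not necessary; see Section~\ref{sec:ext}.

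The inverse problem for the density of states was studied by Kotani \cite{Ko85}, Carmona and Kotani \cite{CK}, and Hur and Remling \cite{HR}. Every admissible pair comes from a stationary family \cite[Theorem 5.4]{HR}, and the question of ergodic realizations is discussed in \cite[Section 9]{HR}. What we need beyond a realization is control of the spectral type on $\{L>0\}$, and this is the content of Theorem~\ref{thm:loc}.

Independent uniform logarithms of norming constants are a standard device in the theory of soliton gases, where they play the role of soliton positions \cite{BDE,Su,CE}. The ensemble \eqref{eq:intro-weights} is a Jacobi version of that device. For the Toda lattice at thermal equilibrium, Aggarwal \cite{Ag} proved a precise relation between spectral weights and localization centers. His argument starts from localization of the eigenvectors, whereas here localization is deduced from the distribution of the weights.

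\section{Admissible pairs and stationary families}

This section collects the facts from potential theory that we use, together with two classical lemmas. We prove the lemmas because our off-diagonal entries are not assumed to be bounded below.

\subsection{Logarithmic potentials}

For a compactly supported measure $\nu$ on $\R$, write
\begin{equation*}
 U^\nu(z)=\int\log|z-t|\dd\nu(t),\qquad \mathcal E(\nu)=\int U^\nu\dd\nu .
\end{equation*}
A Borel set is \emph{polar} if its capacity is zero, and \emph{quasi-everywhere} means outside a polar set. The following facts can be found in \cite{Ra,ST}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} A probability measure with $\mathcal E(\nu)>-\infty$ gives no mass to polar sets. If $\nu,\nu'$ are two such measures, then $\mathcal E(\nu-\nu')\leqslant0$, with equality only for $\nu=\nu'$.
\item\label{P2} Let $X\subset\R$ be compact and nonpolar, with equilibrium measure $\omega_X$. The Green function $g_X=U^{\omega_X}-\log\capa X$ is nonnegative on $\C$, positive and harmonic on $\C\setminus X$, and zero quasi-everywhere on $X$. If $Y\supset X$ is compact, then $g_Y\leqslant g_X$ and $\omega_Y|_X\leqslant\omega_X$.
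\item\label{P3} Polar sets are Lebesgue null. Adding or removing a countable set does not change capacity. Every nonpolar Borel set contains a nonpolar compact set, and capacity is continuous along decreasing sequences of compact sets.
\end{enumerate}

If $(N,\alpha)$ is admissible and $N$ is supported in $[-R,R]$, then
\begin{equation}\label{eq:Ubounded}
 \log\alpha\leqslant U^N\leqslant\log(2R)\quad\text{on }[-R,R].
\end{equation}
In particular, $N$ gives no mass to polar sets and has no atoms.

\subsection{Growth of solutions}

Let $\PP$ be a stationary family and let $\mathcal I$ be its invariant $\sigma$-algebra. Almost surely, $a_n>0$ for all $n$. Hence eigenvalues are simple, and a nonzero solution of $Ju=Eu$ has no two consecutive zeros. The data of the ergodic component containing $J$ are
\begin{equation*}
 N_J=\EE[\mu_0\mid\mathcal I],\qquad \log\alpha_J=\EE[\log a_0\mid\mathcal I],\qquad L_J=U^{N_J}-\log\alpha_J .
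\end{equation*}
The next lemma goes back to Craig and Simon \cite{CS}. It is important that the exceptional set does not depend on $E$.

\begin{lemma}\label{lem:CS}
For almost every $J$ and every $E\in\C$, one has $L_J(E)\geqslant0$, and every nonzero solution of $Ju=Eu$ satisfies
\begin{equation*}
 \liminf_{|n|\to\infty}\frac1{2|n|}\log\big(|u_n|^2+|u_{n+1}|^2\big)\geqslant-L_J(E).
\end{equation*}
\end{lemma}

\begin{proof}
Let $J_{[k,n]}$ be the restriction of $J$ to $[k,n]$, and put $D_{k,n}=\det(E-J_{[k,n]})$. The matrix
\begin{equation*}
 M_n=\frac1{a_n}\begin{pmatrix}E-b_n&-1\\a_n^2&0\end{pmatrix}
\end{equation*}
has determinant one and maps $(u_n,a_{n-1}u_{n-1})$ to $(u_{n+1},a_nu_n)$. By induction,
\begin{equation*}
 M_n\cdots M_1=\frac1{a_1\cdots a_n}\begin{pmatrix}D_{1,n}&-D_{2,n}\\a_n^2D_{1,n-1}&-a_n^2D_{2,n-1}\end{pmatrix}.
\end{equation*}
For fixed $k$ we have $\operatorname{tr}J_{[1,n]}^k=\sum_{x=1}^n\langle\delta_x,J^k\delta_x\rangle+O(1)$. By the ergodic theorem, almost surely the normalized eigenvalue counting measures of the four restrictions above converge weakly to $N_J$, and $n^{-1}\log(a_1\cdots a_n)\to\log\alpha_J$.

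Fix such a $J$. The function $t\mapsto\log|E-t|$ is upper semicontinuous, so for every $E$,
\begin{equation*}
 \limsup_{n\to\infty}\frac1n\log\|M_n\cdots M_1\|\leqslant L_J(E).
\end{equation*}
The same holds for $M_0\cdots M_{-n+1}$. A $2\times2$ matrix of determinant one has norm at least one and has the same norm as its inverse. Both assertions follow.
\end{proof}

\subsection{Kotani's identity}

Let $z=E+i\varepsilon$ with $\varepsilon>0$. Define
\begin{align*}
 m_+(z)&=\langle\delta_1,(J_{[1,\infty)}-z)^{-1}\delta_1\rangle,& Y_+(z)&=a_0^2\im m_+(z),\\
 m_-(z)&=\langle\delta_{-1},(J_{(-\infty,-1]}-z)^{-1}\delta_{-1}\rangle,& Y_-(z)&=a_{-1}^2\im m_-(z).
\end{align*}

\begin{lemma}[\cite{Ko84,Si83}]\label{lem:kotani}
For every ergodic family,
\begin{equation*}
 \EE\log\Big(1+\frac{\varepsilon}{Y_\pm(z)}\Big)=2L(z).
\end{equation*}
\end{lemma}

\begin{proof}
By reflection it suffices to treat $Y_+$. Let $m_{k,n}=\langle\delta_k,(J_{[k,n]}-z)^{-1}\delta_k\rangle$, and let $m_k$ be its limit as $n\to\infty$. The moduli and imaginary parts of all these numbers lie in $[\varepsilon(R+|z|)^{-2},\varepsilon^{-1}]$. By Cramer's rule,
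\begin{equation*}
 \prod_{k=1}^nm_{k,n}=\det(J_{[1,n]}-z)^{-1}.
\end{equation*}
Taking logarithms of moduli and expectations, dividing by $n$, and letting $n\to\infty$ gives $\EE\log|m_0|=-U^N(z)$.

The imaginary part of the identity $1/m_0=b_0-z-a_0^2m_1$ gives $\im m_0=|m_0|^2(\varepsilon+Y_+)$. Therefore
\begin{equation*}
 \log\Big(1+\frac\varepsilon{Y_+}\Big)=\log\im m_0-\log\im m_1-2\log|m_0|-2\log a_0 .
\end{equation*}
The first two terms have the same expectation, and the lemma follows.
\end{proof}

\section{One finite block}\label{sec:block}

In this section and the next, $(N,\alpha)$ is a fixed admissible pair and $N$ is supported in $[-R,R]$ with $R\geqslant1$.

\subsection{Choice of the eigenvalues}

\begin{lemma}\label{lem:nodes}
For $p$ in an infinite set of positive integers, there are distinct points $E_1,\dots,E_p\in[-R,R]$, depending on $p$, and numbers $\eta_p\to0$ with the following properties. Put $\lambda_j=L(E_j)$.
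\begin{enumerate}
\item The measures $p^{-1}\sum_j\delta_{(E_j,\lambda_j)}$ converge weakly to the image of $N$ under $E\mapsto(E,L(E))$.
\item For every $j$,
\begin{equation}\label{eq:nodes}
 \prod_{i\neq j}|E_j-E_i|\geqslant\alpha^p\exp\big(p(\lambda_j-\eta_p)\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_1,X_2,\dots$ be independent with law $N$. They are almost surely distinct. For $j\leqslant m$, put
\begin{equation*}
 \Delta_{j,m}=\frac1m\sum_{i\leqslant m,\ i\neq j}\log|X_j-X_i|-U^N(X_j).
\end{equation*}
By \eqref{eq:Ubounded} and the law of large numbers conditional on $X_1$, we have $\Delta_{1,m}\to0$ almost surely. Choose $\theta_m\to0$ such that $\Delta_{1,m}<-\theta_m$ has probability at most $\theta_m^2$, and call $j\leqslant m$ bad if $\Delta_{j,m}<-\theta_m$. By symmetry and Markov's inequality, there are at most $\theta_mm$ bad indices with probability at least $1-\theta_m$.

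Fix a realization for which this happens for infinitely many $m$ and for which the empirical measures of $(X_j,L(X_j))$ converge to their common law. For each such $m$, let $E_1,\dots,E_p$ be the points with good indices. Since $m-p\leqslant\theta_mm$, the first assertion holds. Each discarded factor is at most $2R$, so
\begin{equation*}
 \sum_{i\neq j}\log|E_j-E_i|\geqslant m\big(U^N(E_j)-\theta_m\big)-\theta_mm\log(2R).
\end{equation*}
By \eqref{eq:Ubounded}, the right-hand side is $pU^N(E_j)-o(p)$, uniformly in $j$. This is \eqref{eq:nodes}.
\end{proof}

\subsection{Choice of the weights}

Let $\phi_1,\dots,\phi_p$ be independent, with $\phi_j$ uniform on $[0,2p\lambda_j]$. If $\lambda_j=0$, this means $\phi_j=0$. Put
\begin{equation*}
 \rho=\sum_{j=1}^pe^{-\phi_j}\delta_{E_j}.
\end{equation*}
Let $J^{(p)}$ be the Jacobi matrix on $\{1,\dots,p\}$ with positive off-diagonal entries whose spectral measure at $\delta_1$ is $\rho/\rho(\R)$. Let $\psi_j$ be its normalized eigenvector at $E_j$, with $\psi_j(1)>0$. We extend $J^{(p)}$ and $\psi_j$ to $\Z$ by zero, so that $J^{(p)}\in\mathcal J_R$.

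\begin{lemma}\label{lem:hopping}
For every value of $\phi$, the entries of $J^{(p)}$ satisfy
\begin{equation*}
 a_1\cdots a_{p-1}\geqslant p^{-1}\alpha^pe^{-p\eta_p}.
\end{equation*}
\end{lemma}

\begin{proof}
By Cramer's rule, $\langle\delta_1,(z-J^{(p)})^{-1}\delta_p\rangle=a_1\cdots a_{p-1}/\prod_i(z-E_i)$. Taking residues gives
\begin{equation*}
 \psi_j(1)\psi_j(p)=\frac{a_1\cdots a_{p-1}}{\prod_{i\neq j}(E_j-E_i)}.
\end{equation*}
We have $\sum_j\psi_j(p)^2=1$ and $\psi_j(1)^2=e^{-\phi_j}/\rho(\R)\geqslant p^{-1}e^{-2p\lambda_j}$. Hence, by \eqref{eq:nodes},
\begin{equation*}
 (a_1\cdots a_{p-1})^{-2}=\sum_j\frac1{\psi_j(1)^2\prod_{i\neq j}|E_j-E_i|^2}\leqslant p^2\alpha^{-2p}e^{2p\eta_p}.\qedhere
\end{equation*}
\end{proof}

\subsection{The level process}

For a nonzero real vector $u\in\ell^2(\Z)$, define
\begin{equation*}
 \xi_u(x)=\log\frac{\sum_{y\leqslant x}u_y^2}{\sum_{y>x}u_y^2}\in[-\infty,\infty],\qquad \Pi_u=\sum_{x:\,|\xi_u(x)|<\infty}\delta_{\xi_u(x)},
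\end{equation*}
and put $\Pi_0=0$. The sequence $\xi_u$ is nondecreasing and tends to $\pm\infty$ as $x\to\pm\infty$. Thus $\Pi_u$ is a locally finite measure on $\R$, and it does not change when $u$ is translated. If $\|u\|=1$, then
\begin{equation}\label{eq:tails}
 \sum_{y\leqslant x}u_y^2\leqslant e^{\xi_u(x)},\qquad \sum_{y>x}u_y^2=\frac1{1+e^{\xi_u(x)}} .
\end{equation}
So a small density of $\Pi_u$ means fast decay of $u$. We write $\Pi+t$ for the translate of a measure $\Pi$ by $t$.

\begin{proposition}\label{prop:level}
For $1\leqslant x\leqslant p-1$,
\begin{equation}\label{eq:level}
 \xi_{\psi_j}(x)=\kappa_j(x)-\phi_j,
\end{equation}
where $\kappa_j(x)$ is finite and depends only on $(\phi_i)_{i\neq j}$. Consequently, if $\lambda_j>0$, then for every Borel set $B\subset\R$, every bounded measurable functional $\Phi$, and every $t\in\R$,
\begin{gather}
 \EE\,\Pi_{\psi_j}(B)\leqslant\frac{|B|}{2\lambda_j},\label{eq:intensity}\\
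 \big|\EE\,\Phi(\Pi_{\psi_j}+t)-\EE\,\Phi(\Pi_{\psi_j})\big|\leqslant\frac{|t|\,\|\Phi\|_\infty}{p\lambda_j}.\label{eq:shift}
\end{gather}
\end{proposition}

\begin{proof}
Let $q_0,\dots,q_{p-1}$ be the orthonormal polynomials of $\rho$. Then $\psi_j(x)=e^{-\phi_j/2}q_{x-1}(E_j)$. By the Cauchy--Schwarz inequality,
\begin{equation*}
 \Big(\sum_{k<x}q_k(E_j)^2\Big)^{-1}=\min\Big\{\int Q^2\dd\rho:\ \deg Q<x,\ Q(E_j)=1\Big\}.
\end{equation*}
The atom at $E_j$ contributes $e^{-\phi_j}$ for every admissible $Q$. Thus the minimum equals $e^{-\phi_j}+e^{-\kappa_j(x)}$, where $e^{-\kappa_j(x)}$ is the same minimum for the measure $\sum_{i\neq j}e^{-\phi_i}\delta_{E_i}$. This number is positive for $x\leqslant p-1$, because a nonzero polynomial of degree at most $p-2$ cannot vanish at $p-1$ points. Therefore
\begin{equation*}
 \sum_{y\leqslant x}\psi_j(y)^2=\frac{e^{-\phi_j}}{e^{-\phi_j}+e^{-\kappa_j(x)}},
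\end{equation*}
which is \eqref{eq:level}.

Now condition on $(\phi_i)_{i\neq j}$. Then $\Pi_{\psi_j}$ is a fixed configuration of $p-1$ points, translated by a uniform variable on an interval of length $2p\lambda_j$. Each point falls in $B$ with probability at most $|B|/(2p\lambda_j)$, which gives \eqref{eq:intensity}. Translating the uniform density by $t$ changes it by at most $|t|/(p\lambda_j)$ in $L^1$, which gives \eqref{eq:shift}.
\end{proof}

\section{The infinite-volume limit}

\subsection{The rooted limit}

Given $\phi$, choose a pair $(j,x)\in\{1,\dots,p\}^2$ with probability $\psi_j(x)^2/p$. The matrix $(\psi_j(x)^2)$ is doubly stochastic. Hence each of $j$ and $x$, taken separately, is uniform and independent of $\phi$. Let $\QQ_p$ be the law of
\begin{equation*}
 (J,E,\lambda,u)=\big(T^xJ^{(p)},\ E_j,\ \lambda_j,\ \psi_j(x+\cdot)\big).
\end{equation*}
It is a measure on the compact metrizable space
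\begin{equation*}
 \mathcal J_R\times[-R,R]\times\big[0,\log(2R/\alpha)\big]\times\mathcal B,
\end{equation*}
where $\mathcal B$ is the closed unit ball of real $\ell^2(\Z)$ with the weak topology. Fix a subsequential weak limit $\QQ$, and let $\PP$ be the law of $J$ under $\QQ$. In the rest of this section, $\EE$ denotes expectation with respect to $\QQ$.

\begin{lemma}\label{lem:limit}
The following hold.
\begin{enumerate}
\item $\PP$ is a stationary family, and $\EE\log a_0\geqslant\log\alpha$.
\item The conditional law of $E$ given $J$ is $\mu_0^J$.
\item $E$ has law $N$, and $\lambda=L(E)$ almost surely. In particular, $\EE\mu_0^J=N$.
\item $Ju=Eu$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x$ is uniform, the law of $J$ under $\QQ_p$ is $T$-invariant up to an error $2/p$ in total variation. Hence $\PP$ is invariant. For $\delta>0$, the function $\log\max\{a_0,\delta\}$ is continuous on $\mathcal J_R$. By Lemma~\ref{lem:hopping}, its mean under $\QQ_p$ is at least $\log\alpha-o(1)$. Letting $p\to\infty$ and then $\delta\downarrow0$ proves (1).

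Assertion (2) holds for $\QQ_p$ by construction. It passes to the limit because $J\mapsto\mu_0^J$ is weakly continuous. Assertion (3) follows from Lemma~\ref{lem:nodes}(1) and assertion (2). Finally, $Ju=Eu$ is a closed condition.
\end{proof}

\subsection{Localization}

A weak limit of unit vectors may vanish. We first show that no mass is lost when $\lambda>0$.

\begin{lemma}\label{lem:tight}
Almost surely on $\{\lambda>0\}$, one has $\|u\|=1$.
\end{lemma}

\begin{proof}
Fix $M,\delta>0$ and $k\geqslant1$. Given $\phi$ and $j$, put $n=\Pi_{\psi_j}([-M,M])$. Let $x_-$ be the last site where $\xi_{\psi_j}<-M$, and let $x_+$ be the first site where $\xi_{\psi_j}>M$. The interval $W=(x_-,x_+]$ has $n+1$ sites, and \eqref{eq:tails} gives
\begin{equation*}
 \sum_{y\in W}\psi_j(y)^2\geqslant1-2e^{-M}.
\end{equation*}
Conditionally on $\phi$ and $j$, the root $x$ has law $\psi_j^2$. So it lies in $W$ with probability at least $1-2e^{-M}$. If $x\in W$ and $n\leqslant k$, then $W\subset[x-k,x+k]$. By \eqref{eq:intensity} and Markov's inequality,
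\begin{equation*}
 \QQ_p\Big(\lambda>\delta,\ \sum_{|y|\leqslant k}u_y^2<1-2e^{-M}\Big)\leqslant2e^{-M}+\frac M{\delta k}.
\end{equation*}
The event is open, so the same bound holds for $\QQ$. Now let $k\to\infty$, then $M\to\infty$, and then $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:density}
On $\{\lambda>0\}$ there is a random variable $\iota\geqslant0$ such that, almost surely,
\begin{equation*}
 \lim_{x\to\pm\infty}\frac{x}{\xi_u(x)}=\iota,\qquad \EE[\iota\mid E]\leqslant\frac1{2L(E)} .
\end{equation*}
\end{lemma}

\begin{proof}
Give the locally finite measures on $\R$ the vague topology. We claim that $u\mapsto\Pi_u$ is continuous at every unit vector of $\mathcal B$. Indeed, weak convergence in $\mathcal B$ to a unit vector is norm convergence, so each $\xi_u(x)$ converges in $[-\infty,\infty]$. By monotonicity in $x$, only a fixed finite set of sites contributes to a given compact subset of $\R$. This proves the claim.

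Let $g(E,\lambda)\geqslant0$ be continuous and zero for small $\lambda$, and let $\Phi$ be bounded and continuous. By Lemma~\ref{lem:tight}, the function $g(E,\lambda)\Phi(\Pi_u)$ is continuous $\QQ$-almost everywhere. We may therefore pass to the limit in \eqref{eq:shift} and, after truncation, in \eqref{eq:intensity}. This gives
\begin{equation*}
 \EE\big[g\,\Phi(\Pi_u+1)\big]=\EE\big[g\,\Phi(\Pi_u)\big],\qquad
 \EE\Big[g\int h\dd\Pi_u\Big]\leqslant\EE\Big[\frac g{2\lambda}\Big]\int h(t)\dd t
\end{equation*}
for every continuous $h\geqslant0$ of compact support. Thus, for $N$-almost every $E$ with $L(E)>0$, the conditional law of $\Pi_u$ given $E$ is invariant under integer translations and has intensity at most $1/(2L(E))$.

By the ergodic theorem, $\Pi_u([0,M))/M$ and $\Pi_u([-M,0))/M$ converge almost surely to a common limit $\iota$, and $\EE[\iota\mid E]\leqslant1/(2L(E))$. Since $u$ has no two consecutive zeros, every $\xi_u(x)$ is finite. As $\xi_u$ is nondecreasing, it follows that $x/\xi_u(x)\to\iota$.
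\end{proof}

\subsection{Rigidity of the ergodic components}

\begin{proposition}\label{prop:rigid}
Almost surely, $N_J=N$ and $\alpha_J=\alpha$. Moreover, $\iota=1/(2L(E))$ almost surely on $\{\lambda>0\}$.
\end{proposition}

\begin{proof}
We estimate $\EE L_J(E)$ from both sides. On $\{\lambda>0\}$, \eqref{eq:tails} and Lemma~\ref{lem:CS} give, as $x\to+\infty$,
\begin{equation*}
 \xi_u(x)\leqslant-\log\big(u_{x+1}^2+u_{x+2}^2\big)\leqslant2x\big(L_J(E)+o(1)\big).
\end{equation*}
Hence $\iota>0$ and $L_J(E)\geqslant1/(2\iota)$. By Jensen's inequality and Lemma~\ref{lem:density},
\begin{equation}\label{eq:jensen}
 \EE[L_J(E)\mid E]\geqslant\EE\Big[\frac1{2\iota}\,\Big|\,E\Big]\geqslant\frac1{2\EE[\iota\mid E]}\geqslant L(E)\quad\text{on }\{\lambda>0\}.
\end{equation}
On $\{\lambda=0\}$ we have $L_J(E)\geqslant0=L(E)$. Therefore
\begin{equation}\label{eq:lower}
 \EE L_J(E)\geqslant\int L\dd N .
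\end{equation}

For the opposite bound, note that $L_J$ depends only on the ergodic component of $J$. By Lemma~\ref{lem:limit}(2),
\begin{equation*}
 \EE L_J(E)=\EE\int L_J\dd\mu_0^J=\EE\int L_J\dd N_J=\EE\,\mathcal E(N_J)-\EE\log a_0 .
\end{equation*}
Here $\mathcal E(N_J)$ is integrable, since $\log\alpha_J\leqslant\mathcal E(N_J)\leqslant\log(2R)$ by Lemma~\ref{lem:CS}. Expand
\begin{equation*}
 \mathcal E(N_J)=\mathcal E(N)+2\int U^N\dd(N_J-N)+\mathcal E(N_J-N).
\end{equation*}
The middle term has mean zero, because $U^N$ is bounded on $[-R,R]$ and $\EE N_J=N$. Using $\EE\log a_0\geqslant\log\alpha$, we obtain
\begin{equation}\label{eq:upper}
 \EE L_J(E)\leqslant\int L\dd N+\EE\,\mathcal E(N_J-N).
\end{equation}

By \ref{P1}, the last term is nonpositive. Comparing with \eqref{eq:lower}, we conclude that it vanishes, so $N_J=N$ almost surely. Equality also holds in \eqref{eq:lower}, and hence throughout \eqref{eq:jensen}. Strict convexity of $t\mapsto1/t$ then gives $L_J(E)=1/(2\iota)=L(E)$ on $\{\lambda>0\}$. On $\{\lambda=0\}$, equality gives $L_J(E)=0=L(E)$. Since $L_J-L=\log(\alpha/\alpha_J)$, we get $\alpha_J=\alpha$.
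\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Almost surely on $\{L(E)>0\}$, the vector $u$ is a normalized eigenvector of $J$ at $E$, and $\xi_u(x)/x\to2L(E)$. By \eqref{eq:tails}, the upper limit in \eqref{eq:rate} is at most $-L(E)$. Lemma~\ref{lem:CS} gives the matching lower limit, since $L_J=L$.

Choose a $\sigma$-compact set of full $\QQ$-measure on which these statements hold, and project it to the variables $(J,E)$. By Lemma~\ref{lem:limit}(2), for $\PP$-almost every $J$, the restriction of $\mu_0^J$ to $\{L>0\}$ is carried by eigenvalues satisfying \eqref{eq:rate}. By stationarity the same holds for every $\mu_n^J$. Each eigenvalue is simple and is an atom of some $\mu_n^J$, so \eqref{eq:rate} holds for all eigenvalues in $\{L>0\}$.

These almost sure properties pass to almost every ergodic component of $\PP$. By Proposition~\ref{prop:rigid}, almost every component has data $(N,\alpha)$. Any such component proves the theorem.
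\end{proof}

\section{Zero Lyapunov exponent and spectral results}

The two results of this section apply to every ergodic family. They determine the spectral type on a set where $L$ vanishes from the geometry of that set.

\subsection{Absolutely continuous spectrum}

A compact set $K\subset\R$ is \emph{weakly homogeneous} if
\begin{equation*}
 \limsup_{h\downarrow0}\frac{|K\cap(E-h,E+h)|}{2h}>0\qquad\text{for every }E\in K.
\end{equation*}
We use the following theorem of Poltoratski and Remling.

\begin{theorem}[{\cite[Theorem 1.1(a)]{PR}}]\label{thm:PR}
Let $\mu$ be a finite measure on $\R$ and let $K$ be a Borel set. Suppose that the boundary values of $\int(t-z)^{-1}\dd\mu(t)$ are purely imaginary Lebesgue almost everywhere on $K$. Then the singular part of $\mu$ is carried by the set of points at which $K$ has Lebesgue density zero.
\end{theorem}

\begin{proposition}\label{prop:ac}
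Let $K$ be weakly homogeneous, and suppose that $L=0$ Lebesgue almost everywhere on $K$. Then, almost surely, all spectral measures are purely absolutely continuous on $K$.
\end{proposition}

\begin{proof}
We follow Kotani's argument \cite{Ko84,Si83}. Let $z=E+i\varepsilon$ and $G(z)=\langle\delta_0,(J-z)^{-1}\delta_0\rangle$. Put $n_\pm=Y_\pm+\varepsilon/2$. From
\begin{equation*}
 1/G=b_0-z-a_0^2m_+-a_{-1}^2m_-
\end{equation*}
we get $|G|\leqslant(n_++n_-)^{-1}\leqslant\frac14(n_+^{-1}+n_-^{-1})$. Since $\log(1+t)\geqslant t/(1+t/2)$ for $t\geqslant0$, Lemma~\ref{lem:kotani} gives $\EE\,n_\pm^{-1}\leqslant2L(z)/\varepsilon$. Hence
\begin{equation*}
 \EE|G(z)|\leqslant\frac{L(E+i\varepsilon)}\varepsilon,\qquad \EE\im G(z)=\partial_\varepsilon L(E+i\varepsilon).
\end{equation*}

The second quantity is a Poisson integral of $N$, so it has a finite limit as $\varepsilon\downarrow0$ for almost every $E$. If also $L(E)=0$, then $L(E+i\varepsilon)/\varepsilon$ has the same limit. Thus $\EE(|G|-\im G)\to0$ for almost every $E\in K$. By Fatou's lemma and Fubini's theorem, almost surely $G(E+i0)$ is purely imaginary for almost every $E\in K$. Theorem~\ref{thm:PR} shows that the singular part of $\mu_0$ gives no mass to $K$. Stationarity gives the same for every $\mu_n$.
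\end{proof}

\subsection{Absence of eigenvalues}

\begin{definition}\label{def:thick}
A nonempty compact set $K\subset\R$ is \emph{thick} if there are a constant $C_0$, lengths $\ell_n\to0$, and finite covers $\mathcal F_n$ of $K$ by nonoverlapping closed intervals of length $\ell_n$ with the following property. For every $I\in\mathcal F_n$ there is a probability measure $\nu_I$ on $K\cap I$ such that
\begin{equation}\label{eq:thick}
 \sup_{t\in\R}\int\log^+\frac{\ell_n}{|s-t|}\dd\nu_I(s)\leqslant C_0 .
\end{equation}
\end{definition}

A thick set is nonpolar, but it may be Lebesgue null.

\begin{proposition}\label{prop:noeig}
Let $K$ be thick, and suppose that $L=0$ quasi-everywhere on $K$. Then, almost surely, $J$ has no eigenvalue in $K$.
\end{proposition}

\begin{proof}
For $I\in\mathcal F_n$ with center $c_I$, put $z_I=c_I+i\ell_n$. We first show that
\begin{equation}\label{eq:sumL}
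 \sum_{I\in\mathcal F_n}L(z_I)\leqslant C_1
\end{equation}
with $C_1$ independent of $n$. Let $D_I$ be the open disc with center $c_I$ and radius $2\ell_n$. Its Green function satisfies $0\leqslant G_I(s,t)\leqslant\log(4\ell_n/|s-t|)$. The function
\begin{equation*}
 h=L+\int_{D_I}G_I(\cdot,t)\dd N(t)
\end{equation*}
is harmonic in $D_I$, and $h\geqslant L\geqslant0$. By \eqref{eq:thick} and \ref{P1}, we have $L=0$ $\nu_I$-almost everywhere. Hence
\begin{equation*}
 \int h\dd\nu_I\leqslant(C_0+\log4)N(D_I).
\end{equation*}
Both $z_I$ and $I$ lie in the closed concentric disc of radius $\ell_n$. By Harnack's inequality, $L(z_I)\leqslant h(z_I)\leqslant9\int h\dd\nu_I$. Every real point lies in at most four of the discs $D_I$, and \eqref{eq:sumL} follows.

Next let $E\in I$ be an eigenvalue of $J$ with normalized eigenvector $u$, and put $\tau_x=\sum_{y>x}u_y^2>0$. Write $J_+=J_{[1,\infty)}$ and $v=u|_{[1,\infty)}$. Then $(J_+-E)v=-a_0u_0\delta_1$, so
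\begin{equation*}
 a_0u_0(J_+-z_I)^{-1}\delta_1=-v+(E-z_I)(J_+-z_I)^{-1}v .
\end{equation*}
Since $|E-z_I|\leqslant2\ell_n$, the right-hand side has norm at most $3\|v\|$. Also, $\im m_+(z_I)=\ell_n\|(J_+-z_I)^{-1}\delta_1\|^2$. It follows that $\ell_n/Y_+(z_I)\geqslant u_0^2/(9\tau_0)$. By concavity of the logarithm,
\begin{equation}\label{eq:eigcost}
 \log\Big(1+\frac{\ell_n}{Y_+(z_I)}\Big)\geqslant\frac19\log\Big(1+\frac{u_0^2}{\tau_0}\Big)=\frac19\log\frac{\tau_{-1}}{\tau_0}.
\end{equation}

Any finite set of eigenvalues in $K$ lies in distinct intervals of $\mathcal F_n$ once $n$ is large. We sum \eqref{eq:eigcost} over such a set and apply Fatou's lemma, Lemma~\ref{lem:kotani}, and \eqref{eq:sumL}. This gives
\begin{equation*}
 \EE\sum_{E\in K}\log\frac{\tau_{-1}}{\tau_0}\leqslant18C_1,
\end{equation*}
where the sum runs over the eigenvalues of $J$ in $K$.

Finally, we use mass transport (see \cite{AL}). Insert the factor $1=\sum_yu_y^2$ and shift the $y$-th term by $y$. By stationarity,
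\begin{equation*}
 \EE\sum_{E\in K}\log\frac{\tau_{-1}}{\tau_0}=\EE\sum_{E\in K}u_0^2\sum_{x\in\Z}\log\frac{\tau_{x-1}}{\tau_x}.
\end{equation*}
The inner sum telescopes to $+\infty$ for every eigenvector. The expectation can therefore be finite only if $\mu_0$ almost surely has no atom in $K$. By stationarity, the same holds for every $\mu_n$.
\end{proof}

\section{Prescribed spectra via equilibrium measures}

\subsection{Two kinds of Cantor subsets}

\begin{lemma}\label{lem:cantor}
Every compact set $X\subset\R$ of positive measure contains a nonempty weakly homogeneous compact set. It also contains a thick compact set of measure zero.
\end{lemma}

\begin{proof}
We choose dyadic lengths $\ell_n$ with $\ell_{n+1}\leqslant\ell_n/4$. A closed dyadic interval $I$ of length $\ell_n$ is called good if $|X\cap I|\geqslant(1-2^{-n-3})\ell_n$. By the Lebesgue density theorem, we can choose $\ell_1$ so that a good interval $I_1$ of this length exists. Given $\ell_n$, we can choose $\ell_{n+1}$ so that, in every good interval of length $\ell_n$, the good subintervals of length $\ell_{n+1}$ have total length at least $(1-2^{-n-2})\ell_n$.

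Start from $\mathcal F_1=\{I_1\}$. Obtain $\mathcal F_{n+1}$ by keeping some of the good subintervals of each member of $\mathcal F_n$, and put $K=\bigcap_n\bigcup_{I\in\mathcal F_n}I$. Every good interval meets the closed set $X$, so $K\subset X$.

If we keep all good subintervals, then for every $I\in\mathcal F_n$,
\begin{equation*}
 |K\cap I|\geqslant\ell_n\prod_{k\geqslant n}(1-2^{-k-2})\geqslant\tfrac34\ell_n .
\end{equation*}
Hence $K$ is weakly homogeneous.

Suppose instead that we keep exactly $\ell_n/(2\ell_{n+1})$ subintervals of each member of $\mathcal F_n$. Then $|K|=0$. For $I\in\mathcal F_n$, let $\nu_I$ be the probability measure on $K\cap I$ that divides the mass equally among the kept subintervals at every step. A member of $\mathcal F_k$ inside $I$ has mass $2^{k-n}\ell_k/\ell_n$.

Let $B$ be an interval of length $r\in[\ell_{k+1},\ell_k]$ with $k\geqslant n$. It meets at most $3r/\ell_{k+1}$ members of $\mathcal F_{k+1}$. Since $r\leqslant4^{n-k}\ell_n$,
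\begin{equation*}
 \nu_I(B)\leqslant6\cdot2^{k-n}\frac r{\ell_n}\leqslant6\Big(\frac r{\ell_n}\Big)^{1/2}.
\end{equation*}
The last bound is trivial for $r\geqslant\ell_n$. Hence the integral in \eqref{eq:thick}, which equals $\int_0^{\ell_n}\nu_I((t-r,t+r))\,r^{-1}\dd r$, is at most $12\sqrt2$. Thus $K$ is thick.
\end{proof}

\subsection{Construction of the admissible pair}

\begin{lemma}\label{lem:add}
Let $X\subset\R$ be compact and nonpolar, and let $d\in\R\setminus X$. For $0<r<\operatorname{dist}(d,X)$, let $K\subset[d-r,d+r]$ be compact and nonpolar, and put $Y=X\cup K$. Then $\omega_Y(K)>0$. Moreover, as $r\to0$ and uniformly in $K$, we have $\omega_Y\to\omega_X$ in total variation and $g_Y\to g_X$ uniformly on compact subsets of $\C\setminus(X\cup\{d\})$.
\end{lemma}

\begin{proof}
Suppose that $\omega_Y(K)=0$. Then $g_Y$ is a nonnegative, nonconstant harmonic function on the connected set $\C\setminus X$. So it is positive on $K$, which contradicts \ref{P2}.

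For small $r$, the inequality $g_Y(d)\geqslant0$ gives
\begin{equation*}
 \log\capa X\leqslant\log\capa Y\leqslant U^{\omega_Y}(d)\leqslant\omega_Y(K)\log r+C,
\end{equation*}
where $C$ depends only on $X$ and $d$. Hence $\omega_Y(K)\to0$. Since $\omega_Y|_X\leqslant\omega_X$, we have $\|\omega_Y-\omega_X\|=2\omega_Y(K)\to0$. The potentials therefore converge locally uniformly off $X\cup\{d\}$. Finally, $\capa Y\to\capa X$ by \ref{P3}.
\end{proof}

\begin{proposition}\label{prop:pair}
Under the assumptions of Theorem~\ref{thm:types}, there are an admissible pair $(N,\alpha)$ and pairwise disjoint compact sets $K_1,K_2,\dots$, with types $t_n\in\{\ac,\sg,\pp\}$, such that the following hold.
\begin{enumerate}
\item $K_n\subset\Sigma_{t_n}$, and every open interval that meets $\Sigma_t$ contains some $K_n$ of type $t$.
\item $N$ is carried by $\bigcup_nK_n$, and $N(K_n)>0$ for every $n$.
\item If $t_n=\ac$, then $K_n$ is weakly homogeneous and $L=0$ quasi-everywhere on $K_n$.
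\item If $t_n=\sg$, then $K_n$ is thick and Lebesgue null, and $L=0$ quasi-everywhere on $K_n$.
\item If $t_n=\pp$, then $L>0$ everywhere on $K_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first assume that $\Sigma_{\ac}\cup\Sigma_{\sg}\neq\emptyset$. Choose a sequence of pairs $(d_n,t_n)$ with $d_n\in\Sigma_{t_n}$ and $t_1\neq\pp$. We arrange that every pair occurs infinitely often and that the points of type $t$ are dense in $\Sigma_t$. Let $\mathcal D=\{d_n:n\geqslant1\}$.

For every $r>0$, the set
\begin{equation*}
 \big(\Sigma_{t_n}\cap[d_n-r,d_n+r]\big)\setminus\mathcal D
\end{equation*}
contains a nonpolar compact set. If $t_n=\pp$, this follows from \ref{P3}. Otherwise the set has positive measure, and Lemma~\ref{lem:cantor} provides a compact subset with the geometry required in (3) or (4). We take $K_n$ to be such a set, with a radius $r=r_n\leqslant1/n$ chosen inductively. This gives (1).

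Let $X_n=K_1\cup\dots\cup K_n$, and let $X_n^0$ be the union of those $K_i$, $i\leqslant n$, whose type is not $\pp$. The compact set $X_{n-1}$ avoids $\mathcal D$, so $d_n\notin X_{n-1}$. By Lemma~\ref{lem:add}, for $n\geqslant2$ we can choose $r_n$ so small that $K_n$ is disjoint from $X_{n-1}$ and
\begin{align}
 &\|\omega_{X_n}-\omega_{X_{n-1}}\|+\|\omega_{X_n^0}-\omega_{X_{n-1}^0}\|\leqslant2^{-n},\label{eq:c1}\\
 &\omega_{X_n}(K_i)\geqslant(1-2^{-n})\,\omega_{X_{n-1}}(K_i)>0\quad\text{for }i<n,\label{eq:c2}\\
 &g_{X_n^0}\geqslant(1-2^{-n})\,g_{X_{n-1}^0}>0\ \text{ on }K_i\quad\text{for }i<n\text{ with }t_i=\pp.\label{eq:c3}
\end{align}
The same lemma gives $\omega_{X_n}(K_n)>0$, so the induction continues.

By \eqref{eq:c1}, the measures $\omega_{X_n}$ and $\omega_{X_n^0}$ converge in total variation to probability measures $\omega$ and $\omega^0$ carried by $\bigcup_nK_n$. The capacities of $X_n$ and $X_n^0$ increase to finite positive limits $c$ and $c^0$. The Green functions decrease to nonnegative subharmonic functions $g$ and $g^0$. Off the real axis,
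\begin{equation*}
 g=U^\omega-\log c,\qquad g^0=U^{\omega^0}-\log c^0 .
\end{equation*}
Subharmonic functions that agree almost everywhere are equal, so these identities hold on $\C$. Define
\begin{equation*}
 N=\tfrac12(\omega+\omega^0),\qquad \alpha=\sqrt{cc^0}.
\end{equation*}
Then $L=\frac12(g+g^0)\geqslant0$, and the pair is admissible.

By \eqref{eq:c2}, we have $\omega(K_i)>0$ for all $i$, which proves (2). If $t_i\neq\pp$, then $g\leqslant g^0\leqslant g_{X_i^0}=0$ quasi-everywhere on $K_i$, which proves (3) and (4). If $t_i=\pp$, then \eqref{eq:c3} gives $g^0>0$ on $K_i$, which proves (5).

If $\Sigma_{\ac}=\Sigma_{\sg}=\emptyset$, carry out the same construction without the sets $X_n^0$, and take $N=\omega$ and $\alpha=c/e$. Then $L=g+1>0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Apply Theorem~\ref{thm:loc} to the pair given by Proposition~\ref{prop:pair}. Since $\EE\mu_m=N$ for every $m$, almost surely all spectral measures are carried by $\bigcup_nK_n$. Since $N(K_n)>0$, the spectral projection of $J$ on $K_n$ is nonzero with positive probability. This event is invariant, so it has probability one.

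We now determine the almost sure spectral type on each $K_n$.
\begin{itemize}
\item If $t_n=\ac$, it is purely absolutely continuous by Proposition~\ref{prop:ac}.
\item If $t_n=\sg$, it is purely singular continuous, because $|K_n|=0$ and Proposition~\ref{prop:noeig} excludes eigenvalues.
\item If $t_n=\pp$, it is pure point by Theorem~\ref{thm:loc}, and \eqref{eq:rate} holds with $L(E)>0$.
\end{itemize}
Thus $\sigma_t(J)$ is contained in the closure of the union of the sets of type $t$, and it meets each of these sets. By Proposition~\ref{prop:pair}(1), $\sigma_t(J)=\Sigma_t$. This proves (1) and (2).

For (3) we use the decoupling argument of Dombrowski \cite{Do}. Suppose that $\operatorname{ess\,inf}a_0=0$. By ergodicity, almost surely there is a set of indices, unbounded in both directions, over which $a_n$ is summable. Then $J$ is a trace class perturbation of a direct sum of finite matrices. By the Kato--Rosenblum theorem, $\sigma_{\ac}(J)=\emptyset$.
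\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
For sufficiency, apply Theorem~\ref{thm:types} with $\Sigma_{\sg}=\emptyset$. If both given sets are empty, take $\Sigma_{\sg}=[0,1]$ instead.

For necessity, note first that $\sigma_{\ac}(J)$ is the support of an absolutely continuous measure, so it is essentially closed. Let $I$ be an open interval that meets $\Sigma_{\pp}$. Almost surely $J$ has an eigenvalue in $I\cap\Sigma_{\pp}$, so $\mu_n(I\cap\Sigma_{\pp})>0$ for some $n$. Hence $N(I\cap\Sigma_{\pp})>0$. The pair $(N,\alpha)$ is admissible by Lemma~\ref{lem:CS}, so $N$ gives no mass to polar sets. Thus $I\cap\Sigma_{\pp}$ is nonpolar.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mott}]
Apply Theorem~\ref{thm:types} with $\Sigma_{\ac}=\Sigma_{\pp}=[-2,2]$, and with $\Sigma_{\sg}=\emptyset$ or $\Sigma_{\sg}=[-2,2]$.
\end{proof}

\section{Extensions and a singular continuous problem}\label{sec:ext}

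We close with two questions that the present method does not settle.

\subsection{Schr\"odinger operators}

Our construction uses the bijection between finite Jacobi matrices and finitely supported probability measures. Changing one spectral weight changes the off-diagonal entries, so the argument does not produce operators with $a_n\equiv1$. Theorem~\ref{thm:types} cannot hold verbatim in that class, since $\alpha=1$ forces the spectrum to have capacity at least one. We expect an analogue of Corollary~\ref{cor:mott} to hold for Schr\"odinger operators, but we do not prove it.

\subsection{Thin singular continuous spectrum}

The proof of Corollary~\ref{cor:pairs} shows that the almost sure singular continuous spectrum is always potentially perfect. It need not be essentially closed, as the Fibonacci Hamiltonian shows \cite{Sut}. We used the stronger hypothesis only to find thick null subsets. A positive answer to the following question would complete the classification of triples.

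\begin{problem}[Potentially perfect singular continuous spectrum]
Does Theorem~\ref{thm:types} remain true if $\Sigma_{\sg}$ is only assumed to be potentially perfect?
\end{problem}

\end{document}
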